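\documentclass[letterpaper]{article}
\usepackage[small]{titlesec}
\usepackage{theorem,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\theoremstyle{change}

\newcommand{\A}{{\mathbb A}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\f}{{\mathrm f}}
\newcommand{\bs}{\backslash}
\newcommand{\p}{\mathfrak p}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\U}{{\rm U}}
\newcommand{\vl}{{\rm vol}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\qed}{\hspace*{\fill}\rule{1ex}{1ex}}
\newenvironment{proof}{\vspace{1ex}\noindent\emph{Proof.}\hspace{0.5em}}{\qed\vspace{2ex}}

\newtheorem{lemma}{Lemma.}[section]
\newtheorem{theorem}[lemma]{Theorem.}
\newtheorem{corollary}[lemma]{Corollary.}
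\newtheorem{proposition}[lemma]{Proposition.}
\newtheorem{remark}[lemma]{Remark.}
\newtheorem{problem}[lemma]{Problem.}

\begin{document}

\title{Mass equidistribution for holomorphic theta lifts on unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove holomorphic quantum unique ergodicity in the weight aspect for theta lifts to $\U(p,q)$ of tempered Hecke eigenforms on a definite unitary group $\U(r)$, when $p+q>4r$. The result is unconditional and holds on compact as well as non-compact Shimura varieties, among them ball quotients of every dimension at least four. It follows that the zero divisors of these forms equidistribute. The proof uses neither Fourier expansions nor bounds for $L$-functions. It expands the autocorrelation of the mass as a sum of matrix coefficients of the Weil representation.
\end{abstract}

\tableofcontents

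\section{Introduction}
\subsection{Holomorphic quantum unique ergodicity}

Let $\cD$ be a Hermitian symmetric domain and $X=\Gamma\bs\cD$ a congruence quotient. A non-zero square-integrable holomorphic modular form on $X$ determines a probability measure, its \emph{mass}, whose density is proportional to the square of its pointwise Petersson norm.

\begin{problem}\label{prob}
Show that the mass of a holomorphic Hecke eigenform on $X$ tends to the uniform measure as the weight tends to infinity, and that its zero divisor equidistributes.
\end{problem}

This is the holomorphic version of the quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS}. See Luo and Sarnak \cite{LS} for the modular curve and Cogdell and Luo \cite{CL} for Siegel modular varieties.

For $\SL(2,\Z)$ the problem was solved by Holowinsky and Soundararajan \cite{HS}, the statement about zeros having been reduced to the statement about mass by Rudnick \cite{Ru}. Sarnak \cite{Sa} had earlier treated CM forms by proving a subconvex bound. Marshall \cite{Ma} and Nelson \cite{Ne} extended \cite{HS} to number fields. Beyond $\GL(2)$, J\"a\"asaari, Lester and Saha \cite{JLS} treated Saito--Kurokawa lifts under the Generalized Riemann Hypothesis.

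All these proofs need a Fourier expansion at a cusp or a triple product formula. Neither is available on a compact quotient of the complex ball of dimension greater than one. The ergodic method of Lindenstrauss \cite{Lin} does not apply either, since a large scalar weight produces no invariance under a non-compact group. We know of no earlier case of Problem \ref{prob} on such a quotient.

In this paper we solve Problem \ref{prob} for a class of Hecke eigenforms on unitary Shimura varieties, namely the theta lifts from definite unitary groups of less than a quarter of the dimension. The problem for arbitrary eigenforms remains open.

\subsection{Theta lifts and the main theorem}\label{s:setup}

Let $F$ be a totally real field with adele ring $\A$, let $E/F$ be a CM extension, and fix a real place $v_0$ of $F$. We fix the following data.
\begin{enumerate}
\item A Hermitian space $V$ over $E$ of dimension $m$, with signature $(p,q)$ at $v_0$, where $p\ge q\ge1$, and definite at the other real places. Put $G=\U(V)$, and give $[G]=G(F)\bs G(\A)$ its invariant probability measure. This quotient is compact if $F\neq\Q$.
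\item A totally definite Hermitian space $W$ over $E$ of dimension $r\geq1$. Put $H=\U(W)$.
\item A Weil representation $\omega$ of $G(\A)\times H(\A)$, with theta series $\theta(g,\Phi)$ for $g\in G(\A)$ and $\Phi$ a smooth vector in $\omega$.
\item A compact open subgroup $K=\prod_{v<\infty}K_v$ of $H(\A_\f)$, and a $K$-fixed smooth vector $\varphi$ in the finite part of $\omega$.
\item A prime $\p$ of $F$ that splits in $E$ and for which $K_\p$ is a maximal compact subgroup of $H(F_\p)\simeq\GL(r,F_\p)$.
\end{enumerate}

The Fock model of $\omega$ at $v_0$ contains the space $\cP$ of polynomials in a $q\times r$ matrix of variables $w$ (see Section \ref{s:fock}). Taking the vacuum vector at the other real places, we regard $\cP$ as a subspace of the archimedean part of $\omega$. It is stable under the compact group $H(F_\infty)$. Let $\cP(d)\subset\cP$ consist of the homogeneous polynomials of degree $d$, and put
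$$
\cA_d(K)=\{f:H(\A_\f)\to\cP(d)\;:\;f(\gamma hu)=\omega_\infty(\gamma)f(h)\text{ for all }\gamma\in H(F),\ u\in K\}.
$$
This is a finite-dimensional space of automorphic forms on $H$, with norm given by $\|f\|^2=\int_{H(F)\bs H(\A_\f)}\|f(h)\|^2\,dh$. The \emph{theta lift} of $f\in\cA_d(K)$ is the function on $[G]$ defined by
\begin{equation}\label{e:lift}
\Theta_f(g)=\int\limits_{H(F)\bs H(\A_\f)}\theta\big(g,f(h)\otimes\omega(h)\varphi\big)\,dh.
\end{equation}
It is a component of a holomorphic modular form whose level is independent of $f$ and whose weight grows with $d$. If $f$ is a Hecke eigenform at almost all primes, then so is $\Theta_f$.

We call a non-zero $f\in\cA_d(K)$ a \emph{tempered eigenform at $\p$} if it is an eigenfunction of the spherical Hecke algebra at $\p$ and its Satake parameters there have absolute value $1$.

\begin{theorem}\label{t:main}
Suppose that $m>4r$. Let $f_j\in\cA_{d_j}(K)$ be tempered eigenforms at $\p$, with $\|f_j\|=1$ and $d_j\to\infty$. Then, for every $\Psi\in L^2([G])$,
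\begin{equation}\label{e:main}
\int_{[G]}\Psi\,|\Theta_{f_j}|^2\,dg-\|\Theta_{f_j}\|_2^2\int_{[G]}\Psi\,dg\longrightarrow0 .
\end{equation}
In particular, if $\inf_j\|\Theta_{f_j}\|_2>0$, then the mass of $\Theta_{f_j}$ equidistributes on $[G]$.
\end{theorem}

The lift can vanish for a bad choice of $\varphi$. The next result shows that at every level there is a choice for which the last hypothesis of the theorem always holds.

\begin{proposition}\label{p:good}
Suppose that $m>4r$. For every $K$ there exist a $K$-fixed vector $\varphi$ and a constant $c>0$ such that $\|\Theta_f\|_2\ge c\|f\|$ for all $d\geq0$ and all $f\in\cA_d(K)$.
\end{proposition}

\begin{remark}
Temperedness at $\p$ specifies a class of forms, and no conjecture is being assumed. By the Ramanujan conjecture for regular algebraic conjugate self-dual representations, which is a theorem \cite{Cl}, it holds whenever the base change of $f$ to $\GL(r,\A_E)$ is generic. For $r=2$ this excludes only the one-dimensional representations. For $r=1$ the proof does not use the hypothesis at $\p$. For $r=2$ the theorem becomes false if the Hecke condition is dropped; see Remark \ref{r:scar}.
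\end{remark}

\subsection{The result in the classical language}

Let $\cD=\{Z\in{\rm M}_{p\times q}(\C):1-Z^*Z>0\}$, which is the unit ball in $\C^p$ when $q=1$. Put $\varrho(Z)=-\log\det(1-Z^*Z)$. Suppose that $r\geq q$. We say that $f\in\cA_{qk}(K)$ has \emph{scalar type $k$} if all its values $P$ satisfy $P(uw)=\det(u)^kP(w)$ for $u\in\U(q)$. This is automatic if $q=1$. For small $K$, these $f$ form a space of dimension $\asymp k^{q(r-q)}$.

Fix $g_\f\in G(\A_\f)$. If $f$ has scalar type $k$, there is a holomorphic modular form $\phi_f$ on $\cD$ of scalar weight $k+r$, for a congruence subgroup $\Gamma$ independent of $f$, such that
\begin{equation}\label{e:classical}
|\Theta_f(g_\infty g_\f)|^2=|\phi_f(Z)|^2e^{-(k+r)\varrho(Z)},\qquad Z=g_\infty\cdot0 .
\end{equation}

\begin{corollary}\label{c:zeros}
Suppose that $m>4r$, and choose $\varphi$ as in Proposition \ref{p:good}. Let $f_j$ be tempered eigenforms at $\p$ of scalar type $k_j\to\infty$. Then the mass of $\phi_{f_j}$ equidistributes on $\Gamma\bs\cD$, and
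$$
\frac1{k_j+r}\,[{\rm div}\,\phi_{f_j}]\longrightarrow\frac i{2\pi}\,\partial\bar\partial\varrho
$$
as currents on $\cD$.
\end{corollary}

On the $p$-dimensional ball, this covers the lifts of Hecke characters when $p\ge4$ and the lifts from $\U(2)$ when $p\ge8$. In general it covers lifts from spaces of dimension $\asymp k^{r-1}$ when $p\ge4r$.

\subsection{The method}

Instead of testing $|\Theta_f|^2$ against automorphic forms, we test it against its own translates. For $y\in G(F_{v_0})$, the product $\Theta_f(g)\Theta_f(gy)$ is a theta series attached to $W\oplus W$. By the Siegel--Weil formula, the square of its norm is an absolutely convergent sum of matrix coefficients, indexed by the rational points of $\U(W\oplus W)$. The subgroup $H\times H$ contributes exactly $\|\Theta_f\|_2^4$. We show that each of the other terms tends to zero, unless the values of $f$ concentrate along a proper rational subspace of $W$. The Hecke operators at $\p$ rule out such concentration. Hence $|\Theta_f|^2$ decorrelates from almost every translate, and this forces equidistribution.

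The expansion of a theta norm into matrix coefficients is due to Rallis \cite{Ra}; see also Li \cite{Li}. Theta kernels have been applied to fourth moments, in a different way, by Khayutin and Steiner \cite{KS}. In excluding concentration, we argue by induction on the dimension of the subspace, as Shem-Tov and Silberman \cite{SS} do for subvarieties. The step at $\p$ is a form of Hecke recurrence, in the spirit of \cite{Lin} and \cite{So}.

\subsection{Notations}

We multiply the form on $W$ by a non-zero element of $E$ of trace zero, so that $V\otimes_EW$ becomes a symplectic space over $F$. The representation $\omega$ depends on an additive character and two splitting characters \cite{Ku}, all of which are fixed. Its inner product is that of the Schr\"odinger model with Tamagawa measure. Smooth vectors are the Schwartz--Bruhat functions in that model.

We write $W'=W_1\oplus W_2$ for the orthogonal sum of two copies of $W$, and $H'=\U(W')$. The Weil representation $\omega'$ of $G(\A)\times H'(\A)$ is normalized so that its restriction to $G\times H\times H$ is $\omega\otimes\omega$. Its theta series then satisfy
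\begin{equation}\label{e:product}
\theta'(g,\Phi_1\otimes\Phi_2)=\theta(g,\Phi_1)\,\theta(g,\Phi_2).
\end{equation}
The Haar measure on $H(F_v)$ gives $K_v$ volume $1$ for each finite $v$. Right translation is denoted by $R$.

\section{Local results}
\subsection{The Fock model}\label{s:fock}

In this subsection and the next, everything is local at $v_0$. Thus $V$ and $W$ are complex vector spaces, and $V=V_+\oplus V_-$ is an orthogonal sum of a positive space of dimension $p$ and a negative space of dimension $q$.

We recall some standard facts; see \cite{KV}. The Heisenberg Lie algebra acts on the smooth vectors of $\omega$ by skew-symmetric operators $X(u)$, which depend real-linearly on $u\in V\otimes W$ and satisfy
\begin{equation}\label{e:cov}
\omega(x)X(u)\omega(x)^{-1}=X(xu),\qquad x\in G\times H.
\end{equation}
The Fock model is the completion of a polynomial ring $\C[z,w]$. The variables $z$ correspond to an orthonormal basis of $V_+\otimes W$, and the variables $w$ to one of $V_-\otimes W$. Multiplication by a variable is adjoint to differentiation in that variable. If $u$ is the corresponding basis vector, these two operators have the same complex span as $X(u)$ and $X(iu)$. The compact groups $\U(V_+)\times\U(V_-)$ and $H$ act by linear substitutions, twisted by characters. We put $\cP=\C[w]$.

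Since elements of $\cP$ do not involve $z$, we have
\begin{equation}\label{e:bdd}
\|X(u)P\|\ll_u\|P\|\qquad\text{for }u\in V_+\otimes W,\ P\in\cP.
\end{equation}
For a subspace $S\subset W$, let $D_S$ be the operator on $\cP$ which gives the degree in the variables belonging to $V_-\otimes S^\perp$. Let $\Pi_{S,J}$ be the orthogonal projection onto the polynomials of degree at most $J$ in these variables. Then
\begin{equation}\label{e:bdd2}
\|X(u)P\|\ll_{u,J}\|P\|\qquad\text{for }u\in V_-\otimes S^\perp,\ P\in\Pi_{S,J}\cP,
\end{equation}
and $\omega(\gamma)\Pi_{S,J}\,\omega(\gamma)^{-1}=\Pi_{\gamma S,J}$ for $\gamma\in H$. We measure the concentration of $P\in\cP$ along $S$ by
$$
\|P\|_S=\|(1+D_S)^{-1/2}P\|.
$$
A bounded sequence $P_j$ satisfies $\|P_j\|_S\to0$ if and only if $\Pi_{S,J}P_j\to0$ for every $J$.

\subsection{Bounds for matrix coefficients}

\begin{lemma}\label{l:basic}
Let $w_1,\dots,w_n$, with $n\ge1$, be part of an orthonormal system of variables for $\cP$, with derivatives $\partial_1,\dots,\partial_n$, and put $D=\sum_i w_i\partial_i$. Let $\cP_0\subset\cP$ be a subspace stable under all the $w_i$ and $\partial_i$. Let $\lambda$ be a linear form on $\cP_0$ such that $|\lambda(\partial_iP)|\le C\|P\|$ for all $i$ and all $P\in\cP_0$. Then
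$$
|\lambda(P)|\le C\sqrt n\,\|(1+D)^{-1/2}P\|\qquad\text{for all }P\in\cP_0.
$$
\end{lemma}
\begin{proof}
Put $Q=(D+n)^{-1}P\in\cP_0$. Since $\sum_i\partial_iw_i=D+n$, we have $P=\sum_i\partial_i(w_iQ)$ and
$$
\sum_i\|w_iQ\|^2=\langle(D+n)Q,Q\rangle=\|(D+n)^{-1/2}P\|^2.
$$
Now apply the hypothesis and the Cauchy--Schwarz inequality.
\end{proof}

The first application says that polynomials concentrated along different subspaces are nearly orthogonal, unless they concentrate along the intersection.

\begin{lemma}\label{l:orth}
Let $S\ne S'$ be subspaces of $W$ of the same dimension, and let $J\ge0$. Then
$$
|\langle\Pi_{S,J}P,\Pi_{S',J}P\rangle|\ll_{S,S',J}\|P\|_{S\cap S'}\,\|P\|\qquad\text{for all }P\in\cP.
$$
\end{lemma}
\begin{proof}
Put $T=S\cap S'$ and $S_1=S\cap T^\perp\neq0$. Let $\cP_0=\Pi_{S,J}\cP$, and let $\lambda(Q)=\langle Q,\Pi_{S',J}P\rangle$ for $Q\in\cP_0$. We have $S_1\subset T^\perp=S^\perp+S'^\perp$. So any $u\in V_-\otimes S_1$ can be written as $u'+u''$, with $u'\in V_-\otimes S^\perp$ and $u''\in V_-\otimes S'^\perp$. By \eqref{e:bdd2},
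$$
\lambda(X(u)Q)=\langle X(u')Q,\Pi_{S',J}P\rangle-\langle Q,X(u'')\Pi_{S',J}P\rangle\ll\|Q\|\,\|P\|.
$$
Hence Lemma \ref{l:basic} applies to the variables belonging to $V_-\otimes S_1$, whose degree operator is $D=D_T-D_S$. On $\cP_0$ we have $1+D_T\le(1+J)(1+D)$. It follows that $\lambda(Q)\ll\|Q\|_T\|P\|$. Take $Q=\Pi_{S,J}P$, and note that $\Pi_{S,J}$ commutes with $D_T$.
\end{proof}

Call $y\in G$ \emph{regular} if $V_-\cap yV_-=0$. Regular elements exist because $p\ge q$. The other elements therefore form a proper real-analytic subset of the connected group $G$, and so almost every $y$ is regular.

For $\gamma\in H'$, put
$$
S_\gamma=W_1\cap\gamma^{-1}W_1,
$$
regarded as a subspace of $W$. We have $S_\gamma=W$ if and only if $\gamma\in H\times H$.

\begin{proposition}\label{p:arch}
Let $y\in G$ be regular and let $\gamma\in H'$ with $\gamma\notin H\times H$. Then, for all $P_1,\dots,P_4\in\cP$,
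$$
\big|\big\langle\omega'(\gamma)(P_1\otimes\omega(y)P_2),\,P_3\otimes\omega(y)P_4\big\rangle\big|\ll_{\gamma,y}\|P_1\|_{S_\gamma}\,\|P_2\|\,\|P_3\|\,\|P_4\|.
$$
\end{proposition}
\begin{proof}
The Heisenberg operators for $\omega'$ are $X(u_1,u_2)=X(u_1)\otimes1+1\otimes X(u_2)$, and they satisfy the analogue of \eqref{e:cov}. Consider the subspace
$$
\cL=(V_+\otimes W_1)\oplus(yV_+\otimes W_2)
$$
of $V\otimes W'$. By \eqref{e:cov} and \eqref{e:bdd},
\begin{equation}\label{e:bdd3}
\|X(u)(P\otimes\omega(y)Q)\|\ll_{u,y}\|P\|\,\|Q\|\qquad\text{for }u\in\cL,\ P,Q\in\cP.
\end{equation}
For the Hermitian form on $V\otimes W'$ we have $\cL^\perp=(V_-\otimes W_1)\oplus(yV_-\otimes W_2)$. As $y$ is regular, the sum of $V_-\otimes W'$ and $yV_-\otimes W'$ is direct, and $\gamma$ preserves each summand. Therefore
$$
(\cL+\gamma^{-1}\cL)^\perp=\cL^\perp\cap\gamma^{-1}\cL^\perp\subset(V_-\otimes S_\gamma)\oplus(yV_-\otimes W_2).
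$$
Let $S_\gamma^\perp\neq0$ be the orthogonal complement of $S_\gamma$ in $W_1$. The space $V_-\otimes S_\gamma^\perp$ is orthogonal to the right hand side above, so
\begin{equation}\label{e:span}
V_-\otimes S_\gamma^\perp\subset\cL+\gamma^{-1}\cL.
\end{equation}

For $P\in\cP$, put $\xi=P\otimes\omega(y)P_2$, $\eta=P_3\otimes\omega(y)P_4$ and $\lambda(P)=\langle\omega'(\gamma)\xi,\eta\rangle$. Given $u\in V_-\otimes S_\gamma^\perp$, use \eqref{e:span} to write $u=u'+\gamma^{-1}u''$ with $u',u''\in\cL$. Then
$$
\lambda(X(u)P)=\langle\omega'(\gamma)X(u')\xi,\eta\rangle-\langle\omega'(\gamma)\xi,X(u'')\eta\rangle .
$$
By \eqref{e:bdd3}, this is $\ll\|P\|\,\|P_2\|\,\|P_3\|\,\|P_4\|$. The proposition now follows from Lemma \ref{l:basic}, applied with $\cP_0=\cP$ to the variables belonging to $V_-\otimes S_\gamma^\perp$.
\end{proof}

\subsection{A vanishing result at the split prime}\label{s:split}

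Let $0<s<r$. Let $M_\p=\GL(s,F_\p)\times\GL(r-s,F_\p)$ be the block diagonal subgroup of $\GL(r,F_\p)$, and let $N$ be the unipotent radical of the upper triangular parabolic subgroup with Levi factor $M_\p$. Let $K_0$ be the standard maximal compact subgroup, and put $N_0=N\cap K_0$, with $\vl(N_0)=1$. For a uniformizer $\varpi$, put
$$
t={\rm diag}(\varpi1_s,1_{r-s}),\qquad\delta=\vl(tN_0t^{-1})<1.
$$
On any smooth representation of $\GL(r,F_\p)$, define
$$
\cU v=\delta^{-1/2}\int_{N_0}ntv\,dn .
$$

Suppose that $\pi$ is irreducible and unramified. Then $\cU$ preserves the space of Iwahori-fixed vectors of $\pi$, which has dimension at most $r!$. This space maps isomorphically to the Jacquet module for the Borel subgroup, and $\cU$ corresponds to the normalized action of $t$; see \cite[Sect.~2]{Ca}. So each eigenvalue of $\cU$ on it is a product of $s$ Satake parameters. If these have absolute value $1$, then the spherical vector $v$ has the following property:
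\begin{equation}\label{e:rec}
\begin{gathered}
Q(\cU)v=0\text{ for some monic polynomial $Q$ of degree $r!$}\\
\text{whose roots all have absolute value $1$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{l:vanish}
Let $\cV$ be a smooth representation of $\GL(r,F_\p)$, and let $\sigma$ be an $M_\p$-invariant seminorm on $\cV$. Let $v\in\cV$ be a $K_0$-fixed vector that satisfies \eqref{e:rec} and $\int_N\sigma(nv)^2\,dn<\infty$. Then $\sigma(xv)=0$ for all $x\in\GL(r,F_\p)$.
\end{lemma}
\begin{proof}
Put $|v'|_*=(\int_N\sigma(nv')^2\,dn)^{1/2}$. This is a seminorm on the subspace of $\cV$ where it is finite. The invariance of $\sigma$ under $t$ gives $|tv'|_*=\delta^{1/2}|v'|_*$.

Let $e_\ell$ denote averaging over the group $N_\ell=t^{-\ell}N_0t^\ell$, which has volume $\delta^{-\ell}$. Then $\cU^\ell v=\delta^{-\ell/2}t^\ell e_\ell v$. With $\beta(n)=\sigma(nv)$, we obtain
$$
|\cU^\ell v|_*=|e_\ell v|_*\le\|e_\ell\beta\|_{L^2(N)}.
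$$
The operators $e_\ell$ are contractions on $L^2(N)$, and $\|e_\ell\beta'\|_2\le\delta^{\ell/2}\|\beta'\|_1$ for compactly supported $\beta'$. So they tend to zero strongly. Thus $|\cU^\ell v|_*\to0$ as $\ell\to\infty$.

Write $Q(x)=\prod_{i=1}^{r!}(x-\alpha_i)$. Put $v_0=v$ and $v_i=(\cU-\alpha_i)v_{i-1}$. For each $i$ we have $|\cU^\ell v_i|_*\to0$. We claim that $|\cU^\ell v_i|_*=0$ for all $\ell\ge0$. This is clear for $i=r!$, since $v_{r!}=0$. If it holds for $i$, then
$$
|\cU^{\ell+1}v_{i-1}|_*=|\alpha_i|\,|\cU^\ell v_{i-1}|_*=|\cU^\ell v_{i-1}|_*.
$$
A constant sequence that tends to zero vanishes, so the claim holds for $i-1$. In particular $|v|_*=0$. Since $\beta$ is locally constant, it vanishes identically. The lemma follows from $\GL(r,F_\p)=M_\p NK_0$.
\end{proof}

\subsection{Test vectors at finite places}

\begin{lemma}\label{l:test}
Suppose that $m\ge2r+2$, and let $v$ be a finite place of $F$. There is a smooth $K_v$-fixed unit vector $\varphi_v$ in $\omega_v$ such that $\langle\omega_v(h)\varphi_v,\varphi_v\rangle=0$ for all $h\in H(F_v)$ outside $K_v$.
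\end{lemma}
\begin{proof}
As a representation of $H(F_v)$, we can realize $\omega_v$ on the Schwartz functions on a vector space $Y$ with values in a smooth unitary representation $\omega_0$, the action being
$$
(\omega_v(h)\phi)(x)=\omega_0(h)\phi(h^{-1}x).
$$
If $v$ splits in $E$, take $Y={\rm M}_{r\times m}(F_v)$; here $\omega_0$ is a character, twisted by the power of $|\det|$ that makes the action unitary. Otherwise $V_v$ has Witt index at least $(m-2)/2\ge r$, and we take the mixed model with $Y=W_v^r$; see \cite{MVW}. In both cases $H(F_v)$ acts freely and properly on the open subset of $Y$ consisting of the elements of rank $r$.

Fix $x_0\in Y$ of rank $r$ and a non-zero vector $e$ in $\omega_0$. Let $K'\subset K_v$ be an open subgroup fixing $e$. Choose a compact open neighborhood $\Omega$ of $x_0$ so small that $h\Omega\cap\Omega\ne\emptyset$ implies $h\in K'$. Let $\phi$ be the average of $1_\Omega\otimes e$ over $K_v$. Then $\phi(x_0)$ is a positive multiple of $e$, so $\phi\neq0$. The support of $\phi$ lies in $K_v\Omega$, which is disjoint from $hK_v\Omega$ for $h\notin K_v$. Take $\varphi_v=\phi/\|\phi\|$.
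\end{proof}

\section{Global results}

We return to the notation of Section \ref{s:setup}, and assume from now on that $m>4r$.

\subsection{The inner product formula}

We use the Siegel--Weil formula in its range of absolute convergence, in the following form.

\begin{theorem}[Weil, Rallis]\label{t:sw}
Let $W_0$ be a totally definite Hermitian space over $E$ with $m>2\dim W_0$. Let $\Phi_1,\Phi_2$ be smooth vectors in the Weil representation $\omega$ attached to $V\otimes W_0$. Then
\begin{equation}\label{e:sw}
\int_{[G]}\theta(g,\Phi_1)\overline{\theta(g,\Phi_2)}\,dg=\sum_{\gamma\in\U(W_0)(F)}\langle\omega(\gamma)\Phi_1,\Phi_2\rangle,
\end{equation}
and both sides converge absolutely.
\end{theorem}

Indeed, the left hand side is a theta integral for the split space $W_0\oplus(-W_0)$. By \cite[Th\'eor\`eme 5]{We}, it equals an absolutely convergent Eisenstein series, which is a sum over the maximal isotropic subspaces of that space. As $W_0$ is anisotropic, these subspaces are the graphs of the elements $\gamma\in\U(W_0)(F)$. The term indexed by $\gamma$ is the matrix coefficient in \eqref{e:sw}; see \cite{Ra} and \cite[Sect.~2]{Li}.

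The theorem applies to both $W$ and $W'$. The vacuum vector is an eigenvector of $\U(W_0)(F_\infty)$. Using it at the infinite places, we see that
\begin{equation}\label{e:abs}
\sum_{\gamma\in\U(W_0)(F)}|\langle\omega_\f(\gamma)\varphi_1,\varphi_2\rangle|<\infty
\end{equation}
for all smooth vectors $\varphi_1,\varphi_2$ in the finite part $\omega_\f$.

Let $h_1,\dots,h_n$ represent $H(F)\bs H(\A_\f)/K$, and let $\nu_i$ be the order of $H(F)\cap h_iKh_i^{-1}$. Then \eqref{e:lift} reads
\begin{equation}\label{e:finite}
\Theta_f(g)=\theta(g,\Phi_f),\qquad\Phi_f=\sum_{i=1}^nf(h_i)\otimes\varphi_i,\qquad\varphi_i=\nu_i^{-1}\omega(h_i)\varphi .
\end{equation}
The vectors $\varphi_i$ do not depend on $f$. Also $\|f\|^2=\sum_i\nu_i^{-1}\|f(h_i)\|^2$, so $\sup_h\|f(h)\|\ll_K\|f\|$.

\medskip
\noindent\textbf{\emph{Proof of Proposition \ref{p:good}.}}
Let $\varphi=\otimes_v\varphi_v$, where each $\varphi_v$ is a $K_v$-fixed unit vector. Such a vector exists: take the spherical vector at almost all places and use Lemma \ref{l:test} at the others. Put
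$$
c_v(h)=\langle\omega_v(h)\varphi_v,\varphi_v\rangle,\qquad c_\varphi=\prod_vc_v,\qquad\epsilon_v=\int_{H(F_v)-K_v}|c_v(h)|\,dh.
$$
By \eqref{e:abs},
$$
\prod_v(1+\epsilon_v)=\int_{H(\A_\f)}|c_\varphi(h)|\,dh=\sum_i\nu_i^{-1}\sum_{\gamma\in H(F)}|c_\varphi(\gamma h_i)|<\infty.
$$
Hence $\sum_v\epsilon_v<\infty$. At the finitely many places where $\epsilon_v\ge1$, replace $\varphi_v$ by the vector of Lemma \ref{l:test}, for which $\epsilon_v=0$. Then $\epsilon_v<1$ for all $v$, and $\prod_v(1-\epsilon_v)>0$.

Now let $f\in\cA_d(K)$. By \eqref{e:sw} and \eqref{e:finite},
$$
\|\Theta_f\|_2^2=\sum_{i,l}\frac1{\nu_i\nu_l}\sum_{\gamma\in H(F)}\langle f(\gamma h_i),f(h_l)\rangle\,c_\varphi(h_l^{-1}\gamma h_i)=\langle R(c_\varphi)f,f\rangle .
$$
On $\cA_d(K)$, the operator $R(c_\varphi)$ is the product of the commuting self-adjoint operators $R(c_v)$, and $\|R(c_v)-1\|\le\epsilon_v$. Therefore $\|\Theta_f\|_2^2\ge\prod_v(1-\epsilon_v)\,\|f\|^2$.\qed

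\subsection{Hecke eigenforms and rational subspaces}

For an $E$-subspace $S$ of $W$, we define $\|\cdot\|_S$ and $\Pi_{S,J}$ using the completion of $S$ at $v_0$.

\begin{proposition}\label{p:noconc}
Let $f_j$ be as in Theorem \ref{t:main}. Then $\|f_j(h)\|_S\to0$ for every proper $E$-subspace $S$ of $W$ and every $h\in H(\A_\f)$.
\end{proposition}
\begin{proof}
We use induction on $s=\dim S$. If $s=0$, then $\|f_j(h)\|_S=(1+d_j)^{-1/2}\|f_j(h)\|\to0$. Let $0<s<r$, and assume the assertion in all smaller dimensions.

Fix $J\geq0$ and a non-principal ultrafilter on the set of indices $j$. Let $\cH$ be the space of bounded sequences in $\cP$, with the inner product $\lim_j\langle P_j,P_j'\rangle$ taken along the ultrafilter, modulo null vectors. For each $E$-subspace $S$ of dimension $s$, define functions $H(\A_\f)\to\cH$ by
$$
\mathbf f(h)=(f_j(h))_j,\qquad\mathbf f_S(h)=(\Pi_{S,J}f_j(h))_j.
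$$
Since $J$ and the ultrafilter are arbitrary, it suffices to prove that $\mathbf f_S=0$.

\medskip
\textbf{Square-integrability.} For fixed $h$, Lemma \ref{l:orth} and the induction hypothesis show that the vectors $\mathbf f_S(h)$ are pairwise orthogonal as $S$ varies. Moreover $\langle\mathbf f(h),\mathbf f_S(h)\rangle=\|\mathbf f_S(h)\|^2$. By Bessel's inequality,
$$
\sum_{\dim S=s}\|\mathbf f_S(h)\|^2\le\|\mathbf f(h)\|^2.
$$
Now fix $S$, and let $M=\U(S)\times\U(S^\perp)$ be its stabilizer in $H$. For $\gamma\in H(F)$ we have $\|\mathbf f_S(\gamma h)\|=\|\mathbf f_{\gamma^{-1}S}(h)\|$. Hence
\begin{equation}\label{e:L2}
\int\limits_{M(F)\bs H(\A_\f)}\|\mathbf f_S(h)\|^2\,dh=\int\limits_{H(F)\bs H(\A_\f)}\;\sum_{\gamma\in M(F)\bs H(F)}\|\mathbf f_{\gamma^{-1}S}(h)\|^2\,dh\le1.
\end{equation}

\medskip
\textbf{The recurrence at $\p$.} Identify $H(F_\p)$ with $\GL(r,F_\p)$ in such a way that $M(F_\p)$ is the group $M_\p$ of Section \ref{s:split}. Choose $x_0\in H(F_\p)$ with $x_0K_\p x_0^{-1}=K_0$, and put $v=R(x_0)\mathbf f_S$. This is a $K_0$-fixed vector in the space $\cV$ of functions $H(\A_\f)\to\cH$ that are right invariant under some open subgroup.

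Each $f_j$ is a spherical Hecke eigenvector in a unitary representation of $H(F_\p)$, so it generates an irreducible unramified representation. By \eqref{e:rec}, we have $Q_j(\cU)R(x_0)f_j=0$ for a monic polynomial $Q_j$ of degree $r!$ with all roots on the unit circle. The limit $Q$ of the $Q_j$ along the ultrafilter has the same properties. The projection $\Pi_{S,J}$ acts on the values of a function, and so commutes with right translations. It follows that $Q(\cU)v=0$.

Fix $h_0\in H(\A_\f)$ with trivial component at $\p$. As $M(F)\bs M(\A_\f)$ is compact, the formula
$$
\sigma(v')^2=\int\limits_{M(F)\bs M(\A_\f)}\|v'(\mu h_0)\|^2\,d\mu
$$
defines an $M_\p$-invariant seminorm on $\cV$. The bound \eqref{e:L2} also holds for $v$. Write it as an iterated integral over $M(\A_\f)\bs H(\A_\f)$ and $M(F)\bs M(\A_\f)$, and restrict the component of the outer variable away from $\p$ to the image of $h_0\prod_{v\neq\p}K_v$. This gives
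$$
\int\limits_{M_\p\bs H(F_\p)}\sigma(R(x)v)^2\,dx<\infty.
$$
By the Iwasawa decomposition, the integral is a positive multiple of $\int_N\sigma(R(n)v)^2\,dn$. Lemma \ref{l:vanish} now shows that $\sigma(R(x)v)=0$, and hence $v(h_0x)=0$, for all $x\in H(F_\p)$. Since $h_0$ was arbitrary, $\mathbf f_S=0$.
\end{proof}

\subsection{Decorrelation and the proof of the main theorem}

For $f\in\cA_d(K)$ and $y\in G(F_{v_0})$, put
$$
C_f(y)=\int_{[G]}|\Theta_f(g)|^2\,|\Theta_f(gy)|^2\,dg.
$$

\begin{proposition}\label{p:decor}
\begin{enumerate}
\item We have $C_f(y)\ll\|f\|^4$, uniformly in $d$, $f$ and $y$. In particular $\|\Theta_f\|_4\ll\|f\|$.
\item If the $f_j$ are as in Theorem \ref{t:main} and $y$ is regular, then $C_{f_j}(y)-\|\Theta_{f_j}\|_2^4\to0$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{e:product}, we have $\Theta_f(g)\Theta_f(gy)=\theta'(g,\Phi_f\otimes\omega(y)\Phi_f)$. Since $m>2\dim W'$, Theorem \ref{t:sw} gives
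\begin{equation}\label{e:expand}
C_f(y)=\sum_{\gamma\in H'(F)}I_f(\gamma,y),\qquad I_f(\gamma,y)=\big\langle\omega'(\gamma)(\Phi_f\otimes\omega(y)\Phi_f),\,\Phi_f\otimes\omega(y)\Phi_f\big\rangle.
\end{equation}
Substitute \eqref{e:finite} for each of the four copies of $\Phi_f$. With $\mathbf i=(i_1,\dots,i_4)$ running over $\{1,\dots,n\}^4$, we get
$$
|I_f(\gamma,y)|\le\sum_{\mathbf i}A_{\mathbf i}(f,\gamma,y)\,B_{\mathbf i}(\gamma),
$$
where
\begin{align*}
A_{\mathbf i}(f,\gamma,y)&=\big|\big\langle\omega'_{v_0}(\gamma)\big(f(h_{i_1})\otimes\omega(y)f(h_{i_2})\big),\,f(h_{i_3})\otimes\omega(y)f(h_{i_4})\big\rangle\big|,\\
B_{\mathbf i}(\gamma)&=\big|\big\langle\omega'_\f(\gamma)(\varphi_{i_1}\otimes\varphi_{i_2}),\,\varphi_{i_3}\otimes\varphi_{i_4}\big\rangle\big|.
\end{align*}
The real places other than $v_0$ contribute factors of absolute value $1$. By unitarity, $A_{\mathbf i}(f,\gamma,y)\ll\|f\|^4$. The numbers $B_{\mathbf i}(\gamma)$ are independent of $f$ and $y$, and they are summable over $\gamma$ by \eqref{e:abs}. This proves the first assertion.

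For the second, note that $\omega(y)$ is unitary and commutes with $H(\A)$. So the terms of \eqref{e:expand} with $\gamma\in H(F)\times H(F)$ add up to
$$
\Big(\sum_{\gamma_1\in H(F)}\langle\omega(\gamma_1)\Phi_f,\Phi_f\rangle\Big)^2=\|\Theta_f\|_2^4,
$$
by Theorem \ref{t:sw} for $W$. For any other $\gamma\in H'(F)$, the space $S_\gamma=W_1\cap\gamma^{-1}W_1$ is a proper $E$-subspace of $W$. Propositions \ref{p:arch} and \ref{p:noconc} then give
$$
A_{\mathbf i}(f_j,\gamma,y)\ll_{\gamma,y}\|f_j(h_{i_1})\|_{S_\gamma}\longrightarrow0 .
$$
By dominated convergence, the sum of $I_{f_j}(\gamma,y)$ over these $\gamma$ tends to zero.
\end{proof}

\noindent\textbf{\emph{Proof of Theorem \ref{t:main}.}}
Put $u_j=|\Theta_{f_j}|^2-\|\Theta_{f_j}\|_2^2$. We must show that $u_j\to0$ weakly in $L^2([G])$. We have
$$
\langle R(y)u_j,u_j\rangle=C_{f_j}(y)-\|\Theta_{f_j}\|_2^4 .
$$
By Proposition \ref{p:decor}, this is bounded uniformly in $j$ and $y$, and tends to zero for almost every $y\in G(F_{v_0})$. In particular the $u_j$ are bounded in $L^2([G])$. For any real-valued $\kappa\in C_c(G(F_{v_0}))$, dominated convergence gives
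$$
\|R(\kappa)u_j\|_2^2=\iint\kappa(y_1)\kappa(y_2)\,\langle R(y_2^{-1}y_1)u_j,u_j\rangle\,dy_1\,dy_2\longrightarrow0.
$$
Hence, for $\Psi\in L^2([G])$,
$$
\limsup_{j\to\infty}|\langle u_j,\Psi\rangle|\le\sup_j\|u_j\|_2\cdot\|\Psi-R(\kappa)^*\Psi\|_2 .
$$
The right hand side tends to zero as $\kappa$ runs through an approximate identity. This proves \eqref{e:main}.\qed

\subsection{Zeros, and the role of the Hecke condition}

The passage from mass to zeros is the argument of Shiffman and Zelditch \cite{SZ} and Rudnick \cite{Ru}.

\medskip
\noindent\textbf{\emph{Proof of Corollary \ref{c:zeros}.}}
Rescale $f_j$ so that $\|\Theta_{f_j}\|_2=1$, and write $\phi_j=\phi_{f_j}$ and $l_j=k_j+r$. By Theorem \ref{t:main}, Proposition \ref{p:good} and \eqref{e:classical}, the functions $|\phi_j|^2e^{-l_j\varrho}$ tend weakly in $L^2(\Gamma\bs\cD)$ to a positive constant. This is the assertion about mass. It implies that for each ball $B$ with compact closure in $\cD$,
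\begin{equation}\label{e:ball}
\int_B|\phi_j|^2e^{-l_j\varrho}\,d\vl\quad\text{tends to a finite positive limit.}
\end{equation}

In particular $\phi_j\neq0$ for large $j$. Consider the plurisubharmonic functions $\psi_j=l_j^{-1}\log|\phi_j|^2$. The mean value inequality on balls of radius $1/l_j$, together with \eqref{e:ball}, gives $\psi_j\le\varrho+O(l_j^{-1}\log l_j)$ uniformly on compact sets. By \cite[Theorem 4.1.9]{Ho}, every subsequence has a further subsequence which either tends to $-\infty$ locally uniformly, or converges in $L^1_{\rm loc}$ to a subharmonic function $\psi\le\varrho$.

The first possibility contradicts \eqref{e:ball}. In the second case, suppose that $\psi\ne\varrho$. By upper semicontinuity, $\psi\le\varrho-2\eta$ on some closed ball $B$, for some $\eta>0$. By Hartogs' lemma, which is part of the theorem just cited, $\psi_j\le\varrho-\eta$ on $B$ for all large $j$ in the subsequence. This again contradicts \eqref{e:ball}.

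Thus $\psi_j\to\varrho$ in $L^1_{\rm loc}(\cD)$. Apply $\frac i{2\pi}\partial\bar\partial$ and the Poincar\'e--Lelong formula.\qed

\begin{remark}\label{r:scar}
Theorem \ref{t:main} fails for arbitrary elements of $\cA_d(K)$. Take $q=1$ and $m>8$. Let $\theta_k=\theta(\,\cdot\,,P_k\otimes\varphi)$ be theta series attached to a Hermitian line, where $P_k=w^k/\sqrt{k!}$ and $\varphi$ is given by Proposition \ref{p:good} for a small level. The case $r=1$ shows that $|\theta_k|^2/\|\theta_k\|_2^2\to1$ weakly in $L^2([G])$. By \eqref{e:product}, the product $\theta_k\theta_0$ is the lift of a form of fixed level on $\U(2)$, supported on a single double coset. Its mass tends to a multiple of $|\theta_0|^2\,dg$. This measure is not uniform, because a non-zero holomorphic form of positive weight cannot have constant Petersson norm. These forms on $\U(2)$ concentrate along a rational line, which is exactly what Proposition \ref{p:noconc} excludes for tempered eigenforms.
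\end{remark}

\begin{thebibliography}{99}

\bibitem{Ca} W.~Casselman.
\newblock The unramified principal series of $\mathfrak p$-adic groups. I. The spherical function.
\newblock {\em Compositio Math.}, 40:387--406, 1980.

\bibitem{Cl} L.~Clozel.
\newblock Purity reigns supreme.
\newblock {\em Int. Math. Res. Not.}, (2):328--346, 2013.

\bibitem{CL} J.~Cogdell and W.~Luo.
\newblock The Bergman kernel and mass equidistribution on the Siegel modular variety.
\newblock {\em Forum Math.}, 23:141--159, 2011.

\bibitem{HS} R.~Holowinsky and K.~Soundararajan.
\newblock Mass equidistribution for Hecke eigenforms.
\newblock {\em Ann. of Math. (2)}, 172:1517--1528, 2010.

\bibitem{Ho} L.~H\"ormander.
\newblock {\em The analysis of linear partial differential operators I}.
\newblock Springer, 1983.

\bibitem{JLS} J.~J\"a\"asaari, S.~Lester, and A.~Saha.
\newblock Mass equidistribution for Saito--Kurokawa lifts.
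\newblock {\em Geom. Funct. Anal.}, 34, 2024.

\bibitem{KV} M.~Kashiwara and M.~Vergne.
\newblock On the Segal--Shale--Weil representations and harmonic polynomials.
\newblock {\em Invent. Math.}, 44:1--47, 1978.

\bibitem{KS} I.~Khayutin and R.~Steiner.
\newblock Theta functions, fourth moments of eigenforms, and the sup-norm problem I.
\newblock arXiv:2009.07194.

\bibitem{Ku} S.~Kudla.
\newblock Splitting metaplectic covers of dual reductive pairs.
\newblock {\em Israel J. Math.}, 87:361--401, 1994.

\bibitem{Li} J.-S. Li.
\newblock Non-vanishing theorems for the cohomology of certain arithmetic quotients.
\newblock {\em J. Reine Angew. Math.}, 428:177--217, 1992.

\bibitem{Lin} E.~Lindenstrauss.
\newblock Invariant measures and arithmetic quantum unique ergodicity.
\newblock {\em Ann. of Math. (2)}, 163:165--219, 2006.

\bibitem{LS} W.~Luo and P.~Sarnak.
\newblock Mass equidistribution for Hecke eigenforms.
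\newblock {\em Comm. Pure Appl. Math.}, 56:874--891, 2003.

\bibitem{Ma} S.~Marshall.
\newblock Mass equidistribution for automorphic forms of cohomological type on $\GL_2$.
\newblock {\em J. Amer. Math. Soc.}, 24:1051--1103, 2011.

\bibitem{MVW} C.~M{\oe}glin, M.-F. Vign\'eras, and J.-L. Waldspurger.
\newblock {\em Correspondances de Howe sur un corps $p$-adique}, volume 1291 of {\em Lecture Notes in Mathematics}.
\newblock Springer, 1987.

\bibitem{Ne} P.~Nelson.
\newblock Mass equidistribution of Hilbert modular eigenforms.
\newblock {\em Ramanujan J.}, 27:235--284, 2012.

\bibitem{Ra} S.~Rallis.
\newblock Injectivity properties of liftings associated to Weil representations.
\newblock {\em Compositio Math.}, 52:139--169, 1984.

\bibitem{Ru} Z.~Rudnick.
\newblock On the asymptotic distribution of zeros of modular forms.
\newblock {\em Int. Math. Res. Not.}, (34):2059--2074, 2005.

\bibitem{RS} Z.~Rudnick and P.~Sarnak.
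\newblock The behaviour of eigenstates of arithmetic hyperbolic manifolds.
\newblock {\em Comm. Math. Phys.}, 161:195--213, 1994.

\bibitem{Sa} P.~Sarnak.
\newblock Estimates for Rankin--Selberg $L$-functions and quantum unique ergodicity.
\newblock {\em J. Funct. Anal.}, 184:419--453, 2001.

\bibitem{SS} Z.~Shem-Tov and L.~Silberman.
\newblock Homogeneity of arithmetic quantum limits for hyperbolic $4$-manifolds.
\newblock {\em Preprint}, 2024.

\bibitem{SZ} B.~Shiffman and S.~Zelditch.
\newblock Distribution of zeros of random and quantum chaotic sections of positive line bundles.
\newblock {\em Comm. Math. Phys.}, 200:661--683, 1999.

\bibitem{So} K.~Soundararajan.
\newblock Quantum unique ergodicity for $\SL_2(\Z)\bs\mathbb H$.
\newblock {\em Ann. of Math. (2)}, 172:1529--1538, 2010.

\bibitem{We} A.~Weil.
\newblock Sur la formule de Siegel dans la th\'eorie des groupes classiques.
\newblock {\em Acta Math.}, 113:1--87, 1965.

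\end{thebibliography}

\end{document}
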